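\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\KK}{\mathbb K}
\title{Solymosi's inequality in finite fields not of prime order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Fix a prime $p$ and write $F=F_{p^k}$. To a set $A\subset F$ we attach the sets
$$A\pm A=\{a\pm b: a,b\in A\},\qquad AA=\{ab: a,b\in A\},$$
and the multiplicative energy
$$E(A)=|\{(a_1,a_2,a_3,a_4)\in A^4: a_1a_2=a_3a_4\}|\ \geq\ \frac{|A|^4}{|AA|}.$$

Adapting an argument of Garaev, Katz and Shen \cite{KS} obtained
$$\max(|A+A|,|AA|)\gtrapprox |A|^{\frac{49}{48}}$$
for sets which are not concentrated on affine images of subfields. Li and Roche-Newton \cite{LR} raised the exponent to $\frac{12}{11}$, and we know of no better published exponent in small characteristic. More is known when $|A|$ is small in terms of $p$. Mohammadi and Stevens \cite{MS} reached $\frac54$ for $|A|\lesssim p^{1/2}$. Lewko \cite{L} recently reached $\frac{52}{41}-\epsilon$ for $|A|\le p^{41/71}$ and $\frac{49}{38}-\epsilon$ for $|A|\le p^{1/3}$. For real numbers, Solymosi \cite{S} used the order of the line to show that $E(A)\lesssim |A+A|^2\log|A|$, which gives the exponent $\frac43$.

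Here we bring Solymosi's inequality to finite fields, including fields of characteristic $2$. In the statement, $\lessapprox$ hides an absolute constant and a power of $\log|F|$.

\begin{main}
Let $A\subset F=F_{p^k}$ with $|A|\le |F|^{1/2}$. Assume one of the following.
\begin{itemize}
\item[(a)] $N$ is a positive integer, $k$ has no prime factor $\le (2N)^N$, and $M=|F|^{1/N}$.
\item[(b)] $k=2$, and $M=1+p^{-1}\max_{c,d\in F}|A\cap(cF_p+d)|^2$.
\item[(c)] $k$ is arbitrary, $|A|\le p^{1/2}$, and $M=1$.
\end{itemize}
Then, for either sign,
\begin{equation}\label{energy}
E(A)\lessapprox M|A\pm A|^2 .
\end{equation}
In particular,
$$\max(|A+A|,|AA|)\gtrapprox M^{-\frac13}|A|^{\frac43}.$$
\end{main}

Case (a) is the principal one. It is uniform in $p$ and asks nothing of $A$ beyond its size. Given $\epsilon>0$, it shows that if all prime factors of $k$ are large enough (for instance, in $F_{2^k}$ with $k$ a large prime), then
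$$\max(|A+A|,|AA|)\gtrapprox|A|^{\frac43-\epsilon}\qquad\text{whenever}\quad |F|^{\epsilon}\le|A|\le|F|^{\frac12}.$$
Case (b) gives the exponent $\frac43$ in $F_{p^2}$ under the familiar condition $|A\cap(cF_p+d)|\le p^{1/2}$. The example $A=F_p$ shows that the factor $M$ is needed there.

We expect \eqref{energy} to hold in every finite field with $M=\max|A\cap(cG+d)|^2/|G|$, the maximum being over all subfields $G$ and all $c,d\in F$. We have not proved this. When $k>2$ has a small prime factor and $|A|>p^{1/2}$, our results do not supersede \cite{KS} and \cite{LR}. What we do prove in every finite field is \eqref{energy} with $M=\Delta(F)$, an invariant of the field defined in \S1.

As in \cite{S}, we look at the part of $A\times A$ lying on popular lines through the origin. Its Fourier transform is a sum of plane waves, so it can be large only at points lying on many lines from a few parallel classes. This reduces \eqref{energy} to an incidence bound in the dual plane. The Szemer\'edi--Trotter theorems of Lewko \cite{L} and of Miao and Xie \cite{MX} give such a bound for $k=1$, but the term $mn/p$ in Lewko's estimate for $m$ points and $n$ lines is too large when $k>1$. We show that an excess of incidences produces a sparse additive polynomial with many roots. From \cite{L} we borrow the use of a polynomial with an extra slope variable, together with its contact with lines of generic slope. Our interpolation is in the style of Stepanov's method. The operators in Lemma \ref{expand} are Hasse derivatives, which Yu \cite{Y} has also applied to incidences.

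\section{Preliminaries}

We put $Q=|F|$, and take logarithms to base $2$. The notations $X\lesssim Y$ and $X=O(Y)$ stand for $X\le CY$, and $X\lessapprox Y$ stands for $X\le C(\log Q)^{C}Y$, with $C$ absolute.

Let $\Delta(F)$ be the largest number $\Delta$ for which some polynomial
$$\sum_{j\in J}c_jx^{p^j},\qquad \emptyset\ne J\subset\{0,\dots,k-1\},\quad c_j\in F\setminus\{0\},$$
has at least $\Delta$ roots in $F$ and satisfies $p^{|i-j|}\ge\Delta$ for all distinct $i,j\in J$. The trace shows that $\Delta(F)\geq|G|$ for every proper subfield $G$. Our first lemma is a weak converse.

\begin{lemma}\label{delta}
If $k$ has no prime factor $\le(2N)^N$, then $\Delta(F)\le Q^{1/N}$.
\end{lemma}

\begin{proof}
Suppose that a polynomial as above has $\Delta>Q^{1/N}$. The gaps in $J$ exceed $k/N$, so $|J|\le N$. By Dirichlet's theorem there is an integer $1\le u\le(2N)^N$ such that each $uj$, $j\in J$, is within $k/(2N)$ of a multiple of $k$. Since $u$ is prime to $k$, the Frobenius map is $\phi^u$ for some generator $\phi$ of $\mathrm{Gal}(F/F_p)$. After composing with a power of $\phi$, our polynomial becomes the map $\sum_{i=0}^h b_i\phi^i(x)$, where $h\le k/N$ and $b_h\neq0$.

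It is classical that such a map has at most $p^h$ zeros. Indeed, if $x_0\neq 0$ is a zero, put $x=x_0w$. The new coefficients sum to zero, so summation by parts gives a map of the same kind, of order $h-1$, evaluated at $\phi(w)-w$. As $w\mapsto\phi(w)-w$ is $p$-to-one, induction applies. Thus there are at most $Q^{1/N}$ roots, a contradiction.
\end{proof}

Let $\KK=F(z)$. The degree of an element of $\KK$ is the larger of the degrees of its reduced numerator and denominator. For $H\in F[x,y,z]$, we write $\deg H$ for the total degree in $x,y$, and $\deg_zH$ for the degree in $z$. We say that $H$ \emph{vanishes on the line} $y=\lambda x+w$ if $H(x,\lambda x+w,\lambda)$ is the zero polynomial. For $P=(x_0,y_0)\in F^2$, let $\nu_P(H)\in[0,\infty]$ be the order at $u=0$ of $H(x_0+u,y_0+zu,z)\in\KK[u]$. The next two lemmas are essentially taken from \cite{L}.

\begin{lemma}\label{contact}
If $H$ vanishes on $\rho$ lines through $P$, then $\nu_P(H)\ge\rho-\deg_zH$.
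\end{lemma}

\begin{proof}
The coefficient of $u^j$ is a polynomial in $z$ of degree at most $j+\deg_zH$ with $\rho$ roots.
\end{proof}

\begin{lemma}\label{bezout}
If $H,H'$ are coprime in $\KK[x,y]$, then
$$\sum_{P\in F^2}\min(\nu_P(H),\nu_P(H'))\le\deg H\deg H'.$$
\end{lemma}

\begin{proof}
If the minimum at $P$ is $\nu$, the local ring at $P$ modulo $(H,H')$ maps onto $\KK[u]/(u^\nu)$. Now use B\'ezout's theorem.
\end{proof}

Fix a large absolute constant $C_0$. Consider a family of nonvertical lines in $F^2$ with at most $K$ slopes and at most $L$ lines of each slope. Let $r$ be an integer and $V$ a real number with
\begin{equation}\label{range}
2\le r\le K\le Q,\qquad V\ge C_0\log Q,\qquad \frac{KL}{r}\le\frac{Q}{C_0}.
\end{equation}
We call a nonempty set $\Omega\subset F^2$ \emph{excessive} if each of its points lies on at least $r$ lines of the family and
\begin{equation}\label{excess}
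|\Omega|\ge400V\Big(\frac{K^3L^2}{r^4}+\frac{KL}{r}\Big).
\end{equation}
For the rest of this section we suppose that \eqref{range} holds and that $\Omega$ is excessive. Counting pairs of lines gives $|\Omega|\le2K^2L^2/r^2$, whence $r^2\ge200VK$. We set
$$s=\Big\lfloor\frac{r^2}{VK}\Big\rfloor,\qquad\text{so that}\qquad \frac{r^2}{2VK}\le s\le\frac rV .$$

\begin{lemma}\label{factor}
There are an irreducible $\Gamma\in F[x,y,z]$ with $d=\deg\Gamma$ satisfying $1\le d<Q$ and with $\deg_z\Gamma\le s$, a set of $B$ lines of the family on which $\Gamma$ vanishes, and a set $\Omega_1\subset\Omega$ of points each lying on at least $r/5$ of these lines, such that
\begin{equation}\label{sizes}
|\Omega_1|\ge\frac{VKd^2}{128r^2},\qquad |\Omega_1|\ge\frac{dVK^2L}{2r^3},\qquad |\Omega_1|r\ge B\max\Big(50V,\frac d{3s}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Shrink $\Omega$ until $m=|\Omega|$ is the least integer allowed by \eqref{excess}. We have $m>r$, since otherwise there would be at least $mr-m^2/2\ge mr/2>KL$ lines. Put $t=\lceil3(m/s)^{1/2}\rceil\le4(m/s)^{1/2}$ and $D=ts$. By \eqref{excess},
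\begin{equation}\label{rich}
\frac{mr}{KL}\ge\max(400V,3t).
\end{equation}
Also $D^2\le16ms\lesssim K^2L^2/r^2+rL\lesssim Q^2/C_0$, so $D<Q$.

The polynomials $S$ with $\deg S<D$ and $\deg_zS<s$ form a space of dimension greater than $D^2s/2>4ms^2$. The requirement $\nu_P(S)\ge s$ amounts to at most $2s^2$ linear conditions, so some $S\ne0$ satisfies it at every $P\in\Omega$. On a line containing $t$ points of $\Omega$, the restriction of $S$ has $D$ zeros counted with multiplicity. Hence $S$ vanishes on that line. By \eqref{rich}, the other lines carry at most $mr/3$ incidences. So at least $m/3$ points each lie on at least $r/2$ lines on which $S$ vanishes.

Discard the fewer than $s$ slopes which are roots of a factor of $S$ in $F[z]$. Let $\Gamma_i$ be the remaining distinct irreducible factors, with $d_i=\deg\Gamma_i$. They are pairwise coprime in $\KK[x,y]$ by Gauss's lemma. Assign each remaining line on which $S$ vanishes to one $\Gamma_i$ vanishing on it. Say $\Gamma_i$ receives $B_i$ lines, of which $r_i(P)$ pass through $P$. Put $w_i(P)=\max(0,r_i(P)-\deg_z\Gamma_i)$. At each of our $m/3$ points, $\sum_iw_i(P)\ge r/2-2s\ge2r/5$. By Lemmas \ref{contact} and \ref{bezout},
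$$\sum_P\sum_{i<j}\min(w_i(P),w_j(P))\le D^2\le\frac{16mr}{V}.$$
If one of our points has $\max_iw_i(P)<r/5$, it contributes at least $r/5$ to the left side. Thus at least $m/4$ points have $r_i(P)\ge r/5$ for some $i$.

Since $\sum d_i\le D$ and $\sum B_i\le KL$, there is an $i$ for which $\Omega_1=\{P\in\Omega:r_i(P)\ge r/5\}$ satisfies
$$|\Omega_1|\ge\frac m8\Big(\frac{d_i}{D}+\frac{B_i}{KL}\Big).$$
Take $\Gamma=\Gamma_i$. The first term is at least $md^2/(8D^2)\ge d^2/(128s)$, and also at least $d(m/s)^{1/2}/32$. This gives the first two bounds in \eqref{sizes}. The third follows from \eqref{rich} and $t\ge d/s$.
\end{proof}

Lemma \ref{contact} gives $\nu_P(\Gamma)\ge r/10$ on $\Omega_1$; in particular $\Gamma(P,z)=0$ there. From Lemma \ref{bezout}, \eqref{sizes} and Gauss's lemma we get the following principle.
\begin{quote}
$(*)$ If $\deg H\le3d$, and $\nu_P(H)\ge r/20$ for at least $\frac{r}{30K}|\Omega_1|$ points $P\in\Omega_1$, then $\Gamma$ divides $H$ in $F[x,y,z]$. If moreover $\deg H<d$, then $H=0$.
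\end{quote}

We shall analyze $\Gamma$ one power of $p$ at a time. Given a set $J$ of indices and $R_i\in\KK$ for $i\in J$, write
$$\mu_i=y^{p^i}-R_ix^{p^i}.$$
With $q=p^j$, a \emph{$j$-expansion} of $H\in F[x,y,z]$ is an identity
$$H=\sum_\alpha\mu^\alpha H_\alpha(x^q,y^q),\qquad \mu^\alpha=\prod_{i\in J,\ i<j}\mu_i^{\alpha_i},\quad 0\le\alpha_i<p,\quad H_\alpha\in\KK[X,Y].$$
Every $H$ has a $0$-expansion. Given a $j$-expansion, define $H_X$ and $H_Y$ by replacing each $H_\alpha$ with $\partial_XH_\alpha$ and $\partial_YH_\alpha$ respectively.

\begin{lemma}\label{expand}
Suppose $H\neq0$ has a $j$-expansion.
\begin{itemize}
\item[(i)] It is unique, each $H_\alpha$ lies in $F[X,Y,z]$, and $\sum_i\alpha_i\deg R_i\le\deg_zH$ if $H_\alpha\ne0$.
\item[(ii)] $H_X$ and $H_Y$ lie in $F[x,y,z]$, with $\deg$ less than $\deg H$ and $\deg_z$ at most $\deg_zH$.
\item[(iii)] If $H_X=H_Y=0$, or if $j\in J$ and $H_X+R_jH_Y=0$, then $H$ has a $(j+1)$-expansion.
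\item[(iv)] If $H$ vanishes on a line whose slope satisfies $R_i(\lambda)=\lambda^{p^i}$ for all $i\in J$ with $i<j$, then so does $H_X+z^qH_Y$.
\end{itemize}
\end{lemma}

\begin{proof}
The $\mu^\alpha$ are homogeneous of distinct degrees $\sum\alpha_ip^i<q$, and monic in $y$. So the term indexed by $\alpha$ is the part of $H$ made of those monomials $x^ay^b$ for which the residues of $a$ and $b$ modulo $q$ add up to $\sum\alpha_ip^i$. We read off $H_\alpha$ from those with $q\mid a$. Writing $R_i=a_i/b_i$ in lowest terms, Gauss's lemma shows that this term is divisible in $F[x,y,z]$ by $\prod(b_iy^{p^i}-a_ix^{p^i})^{\alpha_i}$. This proves (i).

For (ii), note that $H_X$ is obtained from $H$ by replacing each $x^a$ with $\lfloor a/q\rfloor x^{a-q}$, and similarly for $H_Y$. For (iii), the relation holds for each $H_\alpha$ separately by uniqueness, and the kernel of $\partial_X+R\partial_Y$ is spanned over $\KK[X^p,Y^p]$ by the $(Y-RX)^a$ with $0\le a<p$. For (iv), each $\mu_i$ is constant on the line $y=\lambda x+w$, and $Y=\lambda^qX+w^q$ there. Differentiate in $X$.
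\end{proof}

A \emph{flag} is a point of $\Omega_1$ together with one of the $B$ lines passing through it. Subscripts on $\Psi$ below denote partial derivatives.

\begin{lemma}\label{digits}
There are $J\subset\{0,\dots,k-1\}$, nonconstant $R_j\in\KK$ of degree at most $s$ for $j\in J$, and $\Psi\in F[z][Y_j:j\in J]$ of degree less than $p$ in each $Y_j$, such that
$$\Gamma=\Psi(\mu),\qquad\mu=(\mu_j)_{j\in J}.$$
We have $R_j=z^{p^j}$ if $p^j\le r/10$, and the set $J^*=\{j\in J:R_j'\ne0\}$ is nonempty. Call a flag with point $P$ and slope $\lambda$ \emph{good} if
$$R_j(\lambda)=\lambda^{p^j}\ \text{ and }\ \Psi_j(\mu)(P,\lambda)\ne0\ \ (j\in J),\qquad R_j'(\lambda)\ne0\ \ (j\in J^*).$$
Then at least half of the points of $\Omega_1$ belong to at least $r/6$ good flags each.
\end{lemma}

\begin{proof}
We build a $j$-expansion of $\Gamma$ for $j=0,\dots,k$. At step $j$, with $q=p^j$, we put $j$ into $J$ exactly when $\Gamma_Y\ne0$. We discard flags along the way, so that all surviving slopes satisfy $R_i(\lambda)=\lambda^{p^i}$ for the $R_i$ found so far. There will be $O(k)$ discards, each removing $O(|\Omega_1|/V)$ points and $O(s)$ flags at each other point. As $V\ge C_0k$, at least half of the points always survive, each with at least $r/6$ flags. By Lemma \ref{expand}(iv), $\Gamma_X+z^q\Gamma_Y$ vanishes on the line of every surviving flag.

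While $q\le r/10$ nothing is discarded. Lemma \ref{contact} and $(*)$ give $\Gamma_X+z^q\Gamma_Y=0$. If $\Gamma_Y\ne0$ we take $R_j=z^q$, and comparing degrees in $z$ gives $q\le s$.

Let $q_*$ be the least power of $p$ exceeding $r/10$, and let $\mathcal R=\KK[y-zx,x^{q_*},y^{q_*}]$. This ring contains every $\mu_i$. If $H\in\mathcal R$ and $H(P,z)=0$, then $\nu_P(H)\ge q_*$. Suppose $H\in\mathcal R\cap F[x,y,z]$ is nonzero, with $\deg H<d$ and $\deg_zH\le s$. By Lemma \ref{bezout}, $H(P,z)=0$ for at most $10d^2/r=O(|\Omega_1|/V)$ points of $\Omega_1$. So one discard ensures that $H(P,\lambda)\ne0$ at every surviving flag.

Now let $q\ge q_*$. If $\Gamma_Y=0$, then $\Gamma_X=0$ by Lemma \ref{contact} and $(*)$. Otherwise perform the discard for $H=\Gamma_Y$. Every surviving slope at $P$ then satisfies
$$\lambda^q=R_P(\lambda),\qquad\text{where}\quad R_P=-\frac{\Gamma_X(P,z)}{\Gamma_Y(P,z)},\quad\deg R_P\le s.$$
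Points with different $R_P$ share at most $2s$ surviving slopes. If there were $h=\lceil12K/r\rceil$ different functions $R_P$, the number of slopes would be at least
$$\frac{hr}6-h^2s\ge2K-\frac{169K}V>K.$$
So one function $R_j=a/b$, in lowest terms, equals $R_P$ for at least $\frac r{24K}|\Omega_1|$ points. The polynomial $b\Gamma_X+a\Gamma_Y$ vanishes on the lines of the surviving flags at these points, so it is zero by Lemma \ref{contact} and $(*)$. Hence $R_P=R_j$ for all surviving $P$. This function is nonconstant, as $\lambda\mapsto\lambda^q$ is injective. In every case Lemma \ref{expand}(iii) lets us continue.

Since $d<Q$, the $k$-expansion has the form $\Gamma=\Psi(\mu)$. The polynomial $\Psi_j(\mu)\in\mathcal R$ is the nonzero $\Gamma_Y$ of step $j$, and we perform the discard for it. We also discard the at most $2s$ zeros of each $R_j'$, $j\in J^*$. All surviving flags are now good.

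Finally,
\begin{equation}\label{dz}
\partial_z\Gamma=\Psi_z(\mu)-\sum_{j\in J^*}R_j'\,\Psi_j(\mu)\,x^{p^j},
\end{equation}
and $\partial_z\Gamma(P,z)=0$ for $P\in\Omega_1$. If $J^*$ were empty, then $\partial_z\Gamma\in\mathcal R$, so $\Gamma$ would divide $\partial_z\Gamma$ by $(*)$, forcing $\partial_z\Gamma=0$. Also $0\notin J$, since $R_0$ could only be $z$. Then $\Gamma\in F[x^p,y^p,z^p]$ would be a $p$-th power, although it is irreducible.
\end{proof}

We draw two corollaries. The first serves for case (a) of the Main Theorem, and the second for cases (b) and (c).

\begin{corollary}\label{sparse}
$V\le12\Delta(F)$.
\end{corollary}

\begin{proof}
If $i<j$ lie in $J^*$, then $R_j\ne R_i^{p^{j-i}}$, because only the second has zero derivative. The two agree at $r/6$ slopes or more. Hence $r/6\le s+sp^{j-i}$, and so $p^{j-i}\ge V/12$.

By \eqref{sizes} there are at least $|\Omega_1|r/12\ge4VB$ good flags, so some line $y=\lambda x+w$ carries at least $4V$ of them. At $z=\lambda$, each $\mu_j$ takes the constant value $w^{p^j}$ on this line. By \eqref{dz}, the abscissas of these flags solve an equation $\sum_{j\in J^*}c_jx^{p^j}=c$ with all $c_j\in F\setminus\{0\}$. Subtracting one solution from the others, we find that the left side has at least $4V$ roots in $F$.
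\end{proof}

\begin{corollary}\label{linear}
Suppose $k=2$ or $r\le p$. Then $d\le Q/p$, and $\Omega_1$ lies in a coset of an additive subgroup $T\subset F^2$ with $|T|\le d^2$. If $k=2$ then $d=p$.
\end{corollary}

\begin{proof}
The last proof shows that $|J^*|\ge2$. So if $k=2$, then $R_1\ne z^p$, and hence $p>r/10$. In both cases $r\le10p$, so $s\le10p/V<p/10$. A nonconstant rational function of degree less than $p$ has nonzero derivative, so $J^*=J$. By Lemma \ref{expand}(i), $\Psi$ has total degree at most $s$ in the $Y_j$. We claim that this degree is $1$.

Let $o=\min J$. For $i,j\in J\setminus\{o\}$ put
$$\Phi^{ij}=\Psi_{ij}\Psi_o^2-\Psi_{io}\Psi_j\Psi_o-\Psi_{jo}\Psi_i\Psi_o+\Psi_{oo}\Psi_i\Psi_j .$$
Then $\Phi^{ij}(\mu)$ lies in $F[x,y,z]$, with $\deg\le3d$ and $\deg_z\le3s$, by Lemma \ref{expand}(ii).

Fix a line of slope $\lambda$. For a good flag on it with point $P=(x,y)$, put $\xi_j=-R_j'(\lambda)x^{p^j}$. Differentiating $\Gamma(P,z)=0$ once and twice at $z=\lambda$ gives
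$$\sum_j\Psi_j\xi_j=-\Psi_z,\qquad \sum_{i,j}\Psi_{ij}\xi_i\xi_j=\text{an affine function of }\xi,$$
where all coefficients depend only on the line. Eliminating $\xi_o$, we see that $\sum_{i,j\ne o}\Phi^{ij}\xi_i\xi_j$ equals an affine function of $(\xi_j)_{j\ne o}$. This is an equation of degree at most $2d/p$ in $x^p$. Since $p>2$, distinct monomials of degree at most $2$ in the $\xi_j$ give distinct powers of $x$. So if the line carries more than $2d/p$ good flags, every $\Phi^{ij}(\mu)$ vanishes on it. By \eqref{sizes}, the other lines carry at most $2Bd/p\le60|\Omega_1|r/V$ good flags. Thus at least $|\Omega_1|/4$ points each lie on at least $r/12$ lines on which $\Phi^{ij}(\mu)$ vanishes. Lemma \ref{contact} and $(*)$ give
$$\Phi^{ij}(\mu)=\Gamma U,\qquad U\in F[x,y,z],\quad\deg_zU\le3s.$$

We check by induction that $U$ has an $l$-expansion for every $l$. If it has one, then by Lemma \ref{expand}(i) all exponents $\alpha_h$ in the $l$-expansions of $\Gamma$, $U$ and $\Phi^{ij}(\mu)$ are less than $p/2$. By uniqueness, the last identity then holds with $X$, $Y$ and the $\mu_h$, $h<l$, as independent variables. The derivation $\partial_X+R_l\partial_Y$ (or each of $\partial_X,\partial_Y$, if $l\notin J$) kills $\Gamma$ and $\Phi^{ij}(\mu)$. Hence it kills $U$, which therefore has an $(l+1)$-expansion. Taking $l$ large, we conclude that $\Psi$ divides $\Phi^{ij}$ in $\KK[Y_h:h\in J]$.

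Let $P$ be the point of a good flag. At $\mu(P)\in\KK^J$ we have $\Psi=0$ and $\Psi_o\ne0$, so we may solve $\Psi=0$ there by a formal power series $Y_o=\varphi((Y_j)_{j\ne o})$. Along this solution, $\Psi_o^3\partial_i\partial_j\varphi=-\Phi^{ij}=0$. So $\varphi$ is affine up to terms of degree at least $p$. Substituting its affine part for $Y_o$ in $\Psi$ gives a polynomial of degree at most $s$ vanishing to order $p$, hence zero. So $\Psi$ has a factor of degree $1$. It is irreducible over $\KK$ because $\Gamma$ is, and the claim follows.

We now have $\Gamma=c(z)+\sum_{j\in J}c_j(z)\mu_j$, and so $d=p^{\max J}\le Q/p$. Let $T$ be the group of points of $F^2$ at which $\sum c_j\mu_j$ is zero in $\KK$. Then $\Omega_1$ lies in a coset of $T$. If $\lambda$ is the slope of a good flag, then $\sum c_j(\lambda)(y-\lambda x)^{p^j}=0$ on $T$ with $c_j(\lambda)\ne0$, so $y-\lambda x$ takes at most $d$ values on $T$. Two such slopes give $|T|\le d^2$.
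\end{proof}

\section{Modified Solymosi's inequality}

We now apply these corollaries to level sets of a Fourier transform.

\begin{proof}[Proof of the Main Theorem]
By Lemma \ref{delta}, we may replace (a) with the assumption that $F$ is arbitrary and $M=\Delta(F)$. Quadruples containing $0$ contribute at most $4|A|^2$ to $E(A)$, so we assume that $0\notin A$ and $A\ne\emptyset$. Put $\ell=1+\log Q$ and $V=100C_0(\ell^2+M)$.

Let $A_\lambda=\{a\in A:\lambda a\in A\}$, so that $E(A)=\sum_\lambda|A_\lambda|^2$. There are $\tau\ge1$ and a set $\Lambda$ with $\tau/2<|A_\lambda|\le\tau$ for $\lambda\in\Lambda$ and
$$E(A)\lesssim\ell|\Lambda|\tau^2.$$
If $|\Lambda|=1$ we are done. Otherwise choose disjoint $\Lambda_1,\Lambda_2\subset\Lambda$ of size $K=\lfloor|\Lambda|/2\rfloor$, and note that $K\tau\le|A|^2\le Q$. Let $f_i$ be the indicator function of
$$\Pi_i=\{(a,\lambda a):\lambda\in\Lambda_i,\ a\in A_\lambda\}\subset A\times A .$$
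Fix a nontrivial additive character $\chi$ of $F$. The Fourier transform of $f_i$ is
$$\widehat f_i(x,y)=\sum_{(a,b)\in\Pi_i}\chi(ay-bx)=\sum_{\lambda\in\Lambda_i}g_\lambda(y-\lambda x),\qquad g_\lambda(w)=\sum_{a\in A_\lambda}\chi(aw).$$
Since $\Pi_1\pm\Pi_2\subset(A\pm A)^2$, Cauchy--Schwarz and Plancherel give
\begin{equation}\label{cs}
K^4\tau^4\lesssim|A\pm A|^2\,Q^{-2}\sum_{F^2}|\widehat f_1|^2|\widehat f_2|^2 .
\end{equation}

Let $Z_i$ be the set of $(x,y)$ at which
$$|\widehat f_i(x,y)|^2\le64\ell^2\sum_{\lambda\in\Lambda_i}|g_\lambda(y-\lambda x)|^2+VK^2\tau .$$
Sums of points from two different lines through the origin are distinct. So for $\lambda\in\Lambda_1$, the convolution of $f_2$ with the part of $f_1$ of slope $\lambda$ is a sum of $K$ functions of $\ell^2$ norm at most $\tau$. By Plancherel,
\begin{equation}\label{low}
Q^{-2}\sum_{Z_1}|\widehat f_1|^2|\widehat f_2|^2\le(64\ell^2+V)K^3\tau^2,
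\end{equation}
and likewise for $Z_2$. We claim that for $i=1,2$,
\begin{equation}\label{high}
Q^{-2}\sum_{F^2\setminus Z_i}|\widehat f_i|^4\lesssim\ell^6VK^3\tau^2 .
\end{equation}
Granting this, \eqref{cs}, \eqref{low} and Cauchy--Schwarz give $K\tau^2\lesssim\ell^6V|A\pm A|^2$. Hence $E(A)\lesssim\ell^9M|A\pm A|^2$, which is \eqref{energy}. The sum-product estimate follows from $E(A)\ge|A|^4/|AA|$.

To prove \eqref{high}, fix a point outside $Z_i$. There $|\widehat f_i|>2K$, so the terms with $|g_\lambda|<1$ contribute at most half of $|\widehat f_i|$. Hence for some power of two $\beta\in[1,\tau]$, at least $|\widehat f_i|/(4\ell\beta)$ terms have $\beta\le|g_\lambda|<2\beta$. The definition of $Z_i$ then gives $|\widehat f_i|>8\ell\beta$. So there is a power of two $r$ with
\begin{equation}\label{level}
2\le r\le K,\qquad 4\ell\beta r\le|\widehat f_i|<8\ell\beta r .
\end{equation}
The pair $(\beta,r)$ splits $F^2\setminus Z_i$ into at most $\ell^2$ classes. Let $\Omega$ be a nonempty class.

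Each point of $\Omega$ lies on at least $r$ of the lines $y=\lambda x+w$ with $\lambda\in\Lambda_i$ and $|g_\lambda(w)|\ge\beta$. By Plancherel there are at most $L=Q\tau/\beta^2$ such lines of each slope. Since $64\ell^2\beta^2r^2>VK^2\tau$, we have $KL/r\le64\ell^2Q/V$, so \eqref{range} holds. If $\Omega$ is not excessive, then
$$\sum_\Omega|\widehat f_i|^4\lesssim\ell^4\beta^4r^4V\Big(\frac{K^3L^2}{r^4}+\frac{KL}r\Big)\le\ell^4V(K^3\tau^2Q^2+K^4\tau^3Q)\le2\ell^4VK^3\tau^2Q^2 .$$
Summing over the classes gives \eqref{high}. It remains to rule out an excessive $\Omega$, and there are three cases.

In case (a), Corollary \ref{sparse} would give $V\le12M$, which is false.

In case (b) we have $k=2$, and in case (c) we have $r\le K\le|A|^2\le p$. So Corollary \ref{linear} applies to both. When $k=2$ we enlarge $T$, if necessary, to have exactly $p^2=d^2$ elements. Let $T^\perp$ be the annihilator of $T$ under the pairing $\chi(ay-bx)$, and let $W$ be the largest number of points of $A\times A$ in a coset of $T^\perp$. By orthogonality, the sum of $|\widehat f_i|^2$ over any coset of $T$ is at most $|T||\Pi_i|W$. From \eqref{level} and the second bound in \eqref{sizes},
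$$\beta^2r^2\cdot\frac{dVK^2L}{2r^3}\le\sum_{\Omega_1}|\widehat f_i|^2\le d^2K\tau W .$$
As $\beta^2L=Q\tau$, $r\le K$ and $d\le Q/p$, this gives
\begin{equation}\label{last}
V\le\frac{2W}p .
\end{equation}

In case (c) we have $W\le|A|^2\le p$, which contradicts \eqref{last}.

In case (b), $T^\perp$ has $p^2$ elements. If it meets one of the coordinate axes only at the origin, then one coordinate is injective on each of its cosets, so $W\le|A|\le p$. Otherwise $T^\perp=cF_p\times c'F_p$ for some $c,c'\in F$, and its cosets are products of two affine images of $F_p$. Either way $W\le pM$. Then \eqref{last} gives $V\le2M$, a final contradiction.
\end{proof}

\end{document}
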